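\documentclass[11pt]{article}
\usepackage{geometry}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,stmaryrd}

\theoremstyle{plain}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}[prop]{Lemma}
\newtheorem{fact}[prop]{Fact}
\newtheorem{cor}[prop]{Corollary}
\newtheorem{thm}[prop]{Theorem}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\newtheorem*{thmC}{Theorem C}
\newtheorem*{thmD}{Theorem D}
\newtheorem*{thmE}{Theorem E}
\theoremstyle{definition}
\newtheorem{defn}[prop]{Definition}
\newtheorem{ex}[prop]{Example}
\newtheorem{rmk}[prop]{Remark}

\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\gr}{gr}
\newcommand{\C}{\mathbb{C}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\h}{\mathfrak{h}}
\newcommand{\n}{\mathfrak{n}}
\newcommand{\p}{\mathfrak{p}}
\newcommand{\z}{\mathfrak{z}}
\newcommand{\cA}{\mathcal{A}}
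\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\hV}{\widehat{V}}
\newcommand{\hW}{\widehat{W}}
\newcommand{\dorf}[2]{\llbracket #1,#2\rrbracket}

\begin{document}

\title{Quantum Argument Shift for Arbitrary Lie Algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We quantize the argument shift method for every finite-dimensional Lie algebra: when the shift is regular, the Mishchenko--Fomenko algebra lifts to a commutative subalgebra of the enveloping algebra. This solves the lifting form of Vinberg's problem with no hypothesis on the Lie algebra, and its exact form whenever the Mishchenko--Fomenko algebra is free or maximal. The main tool is a lifting theorem, by which formal Casimir functions at a regular point extend to invariant vectors in a completed vacuum module of critical level. As a further application, we quantize the inhomogeneous Gaudin model of an arbitrary Lie algebra. An eight-dimensional example shows that the completion is necessary.
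\end{abstract}

\tableofcontents

\section{Introduction}

The argument shift method of Mishchenko and Fomenko \cite{MF} is one of the basic sources of bi-Hamiltonian systems. Let $\g$ be a finite-dimensional complex Lie algebra and let $a\in\g^*$. The symmetric algebra $S(\g)$ carries two compatible Poisson brackets,
$$\{x,y\}=[x,y],\qquad \{x,y\}_a=a([x,y]),\qquad x,y\in\g .$$
If $F\in S(\g)^\g$ is a Casimir polynomial, the homogeneous components of $\xi\mapsto F(a+\xi)$ are called its shifts. The shifts of all Casimir polynomials generate a Poisson commutative algebra $\cM_a$, the Mishchenko--Fomenko algebra. Many Lie algebras have few Casimir polynomials. For this reason Bolsinov and Zuev \cite{BZ} also shift the formal Casimir functions at $a$, and obtain a Poisson commutative algebra $\cF_a$ with $\cM_a\subset\cF_a\subset S(\g)$.

Vinberg \cite{Vi} asked whether shift algebras can be quantized. His question concerned semisimple Lie algebras, but it makes sense for any $\g$ (see \cite{AP}): is there a commutative subalgebra $\cA\subset U(\g)$ with $\gr\cA=\cM_a$? We call this the exact form of the problem. Its lifting form asks for $\gr\cA\supset\cM_a$, that is, for commuting quantum Hamiltonians with the prescribed principal symbols.

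After work on classical Lie algebras by Nazarov--Olshanski \cite{NO} and Tarasov \cite{Ta}, the problem was solved for semisimple $\g$ and regular $a$ by Rybnikov \cite{Ry} and Feigin--Frenkel--Toledano Laredo \cite{FFT}. These solutions rest on the Feigin--Frenkel theorem \cite{FF92}, which lifts Casimir polynomials to the center of the affine vertex algebra of critical level. Analogous centers have been constructed for particular non-reductive families, such as centralizers \cite{AP} and Takiff algebras \cite{Mo}. For general $\g$, Yakimova \cite{Ya} showed that $U(\g)$ contains a commutative subalgebra of maximal transcendence degree, but her construction does not lift the shift algebras. We know of no earlier solution of either form of the problem for general $\g$.

In this paper $\g$ is arbitrary. It need not be algebraic or unimodular, nor carry an invariant scalar product.

\begin{thmA}
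For every regular $a\in\g^*$ there is a commutative subalgebra $\cA_a\subset U(\g)$, depending only on $\g$ and $a$, such that
$$\gr\cA_a\supset\cF_a\supset\cM_a .$$
\end{thmA}

The exact form follows in the situations in which it is usually posed.

\begin{thmB}
Let $a$ be regular and let $\mathcal B$ be either $\cM_a$ or $\cF_a$. If $\mathcal B$ is freely generated by homogeneous elements, or is maximal Poisson commutative, then $\mathcal B=\gr\cA$ for a commutative subalgebra $\cA\subset U(\g)$.
\end{thmB}

Both results come from a local substitute for the Feigin--Frenkel theorem. Let $\z_a$ be the algebra of $\g[t]$-invariant vectors in the vacuum module of critical level, completed at the point $a$. It has a natural symbol map $\sigma$ to formal functions on $\g^*$ at $a$.

\begin{thmC}
If $a$ is regular, then $\z_a$ is commutative, and $\sigma$ maps it onto the algebra of formal Casimir functions at $a$.
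\end{thmC}

Our strategy resembles in two respects that of Sti\'enon and Xu \cite{SX}. They study a bi-Hamiltonian structure through its recursion operator, and they allow integrability to fail by a controlled term inside a Courant algebroid. Both features have analogues here, although no theorem of \cite{SX} is needed. The shift pencil has in general no recursion operator, but it is cut out of a Poisson--Nijenhuis structure on the dual of a current algebra (Example~\ref{ex:PN}). The resolvent of that Nijenhuis operator will carry $\z_a$ into $U(\g)$. To construct $\z_a$, we let $\g$ act on a family $Y$ of homogeneous spaces and quantize the sections of $TY\oplus T^*Y$. Their commutators reproduce the Courant bracket up to an explicit defect. For a suitable family, the defect can be cancelled at the critical level. This proves Theorem~C for $a$ in some open set, and a dimension count extends it to all regular $a$.

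Several ingredients are due to others. Free field realizations come from Wakimoto \cite{Wa} and Feigin--Frenkel \cite{FF90}. The interpretation of the defect as a Pontryagin class is that of Gorbounov--Malikov--Schechtman \cite{GMS} and Bressler \cite{Br}. The passage from invariant vectors to commuting Hamiltonians follows \cite{FFR,Ry,FFT}. Our polarizations are built by the classical induction of the orbit method \cite{Di}, which also underlies Duflo's theorem \cite{Du}. The new steps are the completion at a regular point, the cancellation of the defect in a family of polarizations, and the passage from generic to regular points.

The same method applies to the Gaudin model, where no freeness hypothesis is needed.

\begin{thmD}
For every regular $a$, the universal inhomogeneous Gaudin algebra $\cG_a\subset S(\g[\tau])$ admits a flat commutative quantization.
\end{thmD}

One might hope to prove Theorem~A by extending the Feigin--Frenkel theorem itself to all Lie algebras. This is impossible.

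\begin{thmE}
There is an eight-dimensional Lie algebra with a Casimir polynomial of degree four which does not lift to the center of the affine vertex algebra of critical level.
\end{thmE}

Two questions are not settled here. We do not treat singular shifts. Also, when $\cM_a$ is neither free nor maximal, we prove the lifting form of Vinberg's problem but not the exact form.

\paragraph{Notations}
For $\xi\in\g^*$, we write $B_\xi(x,y)=\xi([x,y])$ and $\g_\xi=\ker B_\xi$. The index $r$ is the minimum of $\dim\g_\xi$, and $\xi$ is regular if $\dim\g_\xi=r$. We put $b=\frac12(\dim\g+r)$. The critical level is the form $\kappa(x,y)=-\frac12\tr(\ad x\,\ad y)$. The element $x\otimes t^m$ is written $x[m]$, and $\g_-=t^{-1}\g[t^{-1}]$. The symbol $\gr$ refers to the Poincar\'e--Birkhoff--Witt (PBW) filtration. The number of factors of a monomial is called its length. Repeated coordinate indices are summed.

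\section{Preliminaries}

\begin{defn}[\cite{BZ}]
A formal Casimir at $a$ is a series $f=\sum_{n\ge0}f_n$, with $f_n\in S^n(\g)$, such that
$$\{x,f\}+\{x,f\}_a=0,\qquad\forall x\in\g .$$
The algebra generated by the components $f_n$ of all formal Casimirs at $a$ is denoted by $\cF_a$.
\end{defn}

If $F\in S(\g)^\g$, then $\xi\mapsto F(a+\xi)$ is a formal Casimir at $a$. Hence $\cM_a\subset\cF_a$. The following results are used only in Corollary~\ref{cor:complete}.

\begin{fact}[\cite{Bo,BZ,PY}]\label{fact}
Assume that the non-regular elements of $\g^*$ form a subset of codimension at least two, and let $a$ be regular.
\begin{enumerate}
\item The algebra $\cF_a$ has transcendence degree $b$.
\item Suppose that $\g$ is algebraic and that $S(\g)^\g$ contains $r$ algebraically independent homogeneous elements whose degrees add up to $b$. Then $\cM_a$ is freely generated by their $b$ non-constant shifts.
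\end{enumerate}
\end{fact}

\begin{ex}\label{ex:PN}
Let $N$ be multiplication by $\tau$ on the current algebra $\g[\tau]$. Its Nijenhuis torsion vanishes, and the deformed bracket is
$$[Nx,y]+[x,Ny]-N[x,y]=\tau[x,y].$$
Thus the dual of $\g[\tau]/\tau^2\g[\tau]$ is a Poisson--Nijenhuis manifold. Its affine subspace defined by the equations $x\tau=a(x)$ is a Poisson submanifold for both brackets. They restrict there to $\{\cdot,\cdot\}$ and $\{\cdot,\cdot\}_a$.
\end{ex}

Let $\widehat\g_a=\g[t,t^{-1}]\oplus\C\mathbf 1$ be the central extension with bracket
\begin{equation}\label{eq:affine}
[x[m],y[n]]=[x,y][m+n]+\big(m\,\delta_{m+n,0}\,\kappa(x,y)+\delta_{m+n,-1}\,a([x,y])\big)\mathbf 1 .
\end{equation}
This is the affine Lie algebra of critical level, in which $x[-1]$ has been shifted by the scalar $a(x)$. The cocycle vanishes on $\g[t]$ and on $\g_-$.

The vacuum module $V$ is generated by a vector $1$ which is killed by $\g[t]$ and fixed by $\mathbf 1$. As a $\g_-$-module it is $U(\g_-)$, whatever $a$ may be. We grade it by $\deg x[-k]=k$ and set
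$$\hV=\prod_{j\ge0}V_j,\qquad F^n=\prod_{j\ge n}V_j .$$
Thus $\hV$ is an associative algebra, and $F^n$ is an ideal of finite codimension. For $n\le0$ we have $F^n=\hV$.

\begin{lem}\label{lem:split}
For $m\ge0$, the operator $x[m]$ on $V$ is a sum $x[m]'+x[m]''$, where $x[m]'$ has degree $-m$ and is independent of $a$, while $x[m]''$ has degree $-m-1$ and is linear in $a$. The operator $x[m]''$ lowers the PBW filtration by one, and induces on $S(\g_-)$ the derivation
$$y[-k]\mapsto\delta_{k,m+1}\,a([x,y]).$$
\end{lem}

\begin{proof}
Move $x[m]$ to the right through a monomial, using Eq.~\eqref{eq:affine}. A central term absorbs the operator being moved, so $a$ occurs at most once in each resulting term. It lowers the degree by one additional unit when it does occur. Such a term has lost at least one factor, and exactly one if only one commutator was taken.
\end{proof}

In particular $x[m]F^n\subset F^{n-m-1}$, so $\widehat\g_a$ acts continuously on $\hV$.

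\begin{defn}
We put $\z_a=\{S\in\hV\mid x[m]S=0,\ \forall x\in\g,\ m\ge0\}$. The symbol map $\sigma:\hV\to\prod_nS^n(\g)$ is the continuous algebra homomorphism with $\sigma(x[-1])=x$ and $\sigma(x[-k])=0$ for $k\ge2$.
\end{defn}

Let $T$ be the derivation of $\hV$ given by $Tx[-k]=k\,x[-k-1]$.

\begin{lem}\label{lem:basic}
The space $\z_a$ is a closed subalgebra of $\hV$, stable under $T$. For $S\in\z_a$, the series $\sigma(S)$ is a formal Casimir at $a$.
\end{lem}

\begin{proof}
If $S\in\z_a$, the universal property of $V$ and continuity show that $v\mapsto vS$ commutes with $\widehat\g_a$. Hence $\z_a$ is closed under products. The derivation $-d/dt$ preserves $\g[t]$ and the cocycle in Eq.~\eqref{eq:affine}. Therefore $[T,x[m]]=-m\,x[m-1]$, and $T\z_a\subset\z_a$. Finally, $x[0]$ acts on $\hV$ as a derivation, and $\sigma(x[0]v)=\{x,\sigma(v)\}+\{x,\sigma(v)\}_a$, as one sees on generators.
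\end{proof}

\section{Balanced polarizations}

A polarization at $\xi\in\g^*$ is a subalgebra of $\g$ which is a maximal isotropic subspace for $B_\xi$. The weights of a module over a solvable Lie algebra are the characters occurring in a composition series, counted with multiplicity.

\begin{defn}
A polarization $\p$ is balanced if it is solvable and the nonzero weights of $\p$ on $\g/\p$ are the negatives of its nonzero weights on $\p$.
\end{defn}

\begin{ex}\label{ex:borel}
If $\g$ is reductive and $\xi$ is regular semisimple, any Borel subalgebra containing $\g_\xi$ is a balanced polarization at $\xi$.
\end{ex}

\begin{prop}\label{prop:balanced}
The points of $\g^*$ which admit a balanced polarization form a Zariski dense subset.
\end{prop}

\begin{proof}
We use induction on $\dim\g$. The subset in question is stable under nonzero scalars. Once it is dense, it therefore meets each affine hyperplane not containing $0$ in a dense subset of that hyperplane.

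\smallskip
\noindent\textsc{First case.} Assume that $\g$ has an abelian ideal $\n$ which is non-central or has dimension at least two. Choose $\nu\ne0$ in $\n^*$ such that the pairing $(x,y)\mapsto\nu([x,y])$ on $\g\times\n$ has maximal rank. Let $\h\subset\g$ and $\n_1\subset\n$ be its two kernels. Then $\h$ is a subalgebra containing $\n$, and $\g/\h\cong(\n/\n_1)^*$ as $\h$-modules. Since the rank is maximal, the pairing defined by any other $\nu'\in\n^*$ vanishes on $\h\times\n_1$. Thus $[\h,\n_1]=0$.

Put $\n_0=\ker\nu$. We have $[\h,\n]\subset\n_0$, so $\n_0$ is an ideal of $\h$ and $\n/\n_0$ is central in $\bar\h=\h/\n_0$. Our assumption on $\n$ gives $\dim\bar\h<\dim\g$. As $\xi$ runs over the extensions of $\nu$ to $\g$, the induced form $\bar\xi$ runs over an affine hyperplane of $\bar\h^*$ not containing $0$. So, for a dense set of extensions, $\bar\xi$ has a balanced polarization $\bar\p$.

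The preimage $\p\subset\h$ of $\bar\p$ is solvable and contains $\n$. Its $B_\xi$-orthogonal lies in $\n^\perp=\h$, and hence equals $\p$. So $\p$ is a polarization at $\xi$. Its weights on $\p$ are those on $\bar\p$ and $\n_0$, and its weights on $\g/\p$ are those on $\bar\h/\bar\p$ and $(\n/\n_1)^*$. Since $\h$ acts trivially on $\n/\n_0$ and on $\n_1$, the modules $\n_0$ and $\n/\n_1$ have the same nonzero weights. Thus $\p$ is balanced. The admissible $\nu$ form a dense open subset of $\n^*$, which finishes this case.

\smallskip
\noindent\textsc{Second case.} Assume that every abelian ideal is central and has dimension at most one. Let $\mathfrak c$ be the center. If $\g/\mathfrak c$ is semisimple or zero, then $\g$ is reductive and Example~\ref{ex:borel} applies. Otherwise, let $\n$ be the preimage in $\g$ of a nonzero abelian ideal of $\g/\mathfrak c$. The center of $\n$ is an abelian ideal of $\g$, so it equals $\mathfrak c$. Hence $\dim\mathfrak c=1$ and $\n$ is a Heisenberg algebra.

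Choose $\nu\in\n^*$ nonzero on $\mathfrak c$. Put $E=\ker\nu$ and $\mathfrak l=\{x\in\g\mid\nu([x,\n])=0\}$. Then $E$ is symplectic for $B_\nu$, and the subalgebra $\mathfrak l$ acts on it symplectically. For every extension $\xi$ of $\nu$, the decomposition $\g=\mathfrak l\oplus E$ is $B_\xi$-orthogonal.

By induction, $\xi|_{\mathfrak l}$ has a balanced polarization $\mathfrak q$ for a dense set of extensions. Lie's theorem provides a $\mathfrak q$-stable Lagrangian subspace $\Lambda\subset E$. Then $[\Lambda,\Lambda]=0$, and $\p=\mathfrak q\oplus\Lambda$ is a solvable polarization at $\xi$. Its weights vanish on $\Lambda$, which acts nilpotently on $\g$. As $\mathfrak q$-modules, $\g/\p\cong\mathfrak l/\mathfrak q\oplus\Lambda^*$. So $\p$ is balanced, and we conclude by letting $\nu$ vary.
\end{proof}

\begin{cor}\label{cor:family}
Put $l=\dim\g$. There are a nonempty set $O$ of regular elements, open in the usual topology, and bases $e_1(\xi),\dots,e_l(\xi)$ of $\g$ depending holomorphically on $\xi\in O$, with the following properties.
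\begin{enumerate}
\item The first $b$ vectors span a polarization $\p_\xi$ at $\xi$.
\item The action of $\p_\xi$ on $\g$ is upper triangular in this basis, with diagonal entries $\chi_1,\dots,\chi_l\in\p_\xi^*$.
\item There are subsets $I\subset\{1,\dots,b\}$ and $I'\subset\{b+1,\dots,l\}$, and a bijection $i\mapsto i'$ between them, all independent of $\xi$, such that $\chi_{i'}=-\chi_i$ for $i\in I$ and $\chi_i=0$ for $i\notin I\cup I'$.
\end{enumerate}
\end{cor}

\begin{proof}
There are finitely many choices of $I$, $I'$ and the bijection. For each choice, the pairs consisting of a regular $\xi$ and a basis with these properties form an algebraic variety. By Proposition~\ref{prop:balanced} and Lie's theorem, an irreducible component of one of these varieties dominates $\g^*$. By generic smoothness, its projection to $\g^*$ has a local holomorphic section.
\end{proof}

\section{Courant lifts and their defects}\label{sec:defect}

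Let $Y$ be a germ of complex manifold, with ring of holomorphic functions $\cO$ and module of $1$-forms $\Omega^1$. On the sections of $TY\oplus T^*Y$ we use the pairing and the Dorfman form of the Courant bracket:
\begin{gather*}
\langle X+\alpha,X'+\alpha'\rangle=i_X\alpha'+i_{X'}\alpha,\\
\dorf{X+\alpha}{X'+\alpha'}=[X,X']+\mathcal L_X\alpha'-i_{X'}d\alpha .
\end{gather*}
Suppose that $\g$ acts on $Y$ through a Lie algebra homomorphism $x\mapsto X_x$. We abbreviate $i_{X_x}$ and $\mathcal L_{X_x}$ to $i_x$ and $\mathcal L_x$. A linear map $\alpha:\g\to\Omega^1$ lifts the action to the sections $X_x+\alpha_x$.

\begin{defn}
The defect of $\alpha$ is the bilinear map $D\alpha:\g\times\g\to\cO\oplus\Omega^1$ given by
$$D\alpha(x,y)=\big(i_x\alpha_y+i_y\alpha_x,\ \ \mathcal L_x\alpha_y-i_yd\alpha_x-\alpha_{[x,y]}\big).$$
Two bilinear maps are equivalent, written $\equiv$, if their difference is a defect.
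\end{defn}

The defect measures how far the lift is from being isotropic and from preserving brackets. It is linear in $\alpha$.

An equivariant bundle on $Y$ is a free $\cO$-module of finite rank on which $\g$ acts by operators that read $X_x+J_x$ in a frame. The matrices $J_x$ satisfy
\begin{equation}\label{eq:cocycle}
J_{[x,y]}=X_xJ_y-X_yJ_x+[J_x,J_y].
\end{equation}
We attach to them the bilinear map
$$p_1(J)(x,y)=\big(\tr(J_xJ_y),\ \tr(dJ_x\,J_y)\big).$$
The next lemma is a local form of the invariance of the equivariant first Pontryagin class; compare \cite{GMS,Br}.

\begin{lem}\label{lem:frame}
Up to equivalence, $p_1(J)$ does not depend on the frame.
\end{lem}

\begin{proof}
A constant change of frame leaves $p_1(J)$ unchanged. Any invertible matrix over $\cO$ is a constant matrix times $\exp\epsilon$, with $\epsilon$ a matrix over $\cO$. Along the path of frames given by $\exp(\lambda\epsilon)$, $0\le\lambda\le1$, we have $\dot J_x=X_x\epsilon+[J_x,\epsilon]$. Put $\alpha_x=\tr(J_x\,d\epsilon)$. Cyclicity of the trace gives
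\begin{align*}
\tfrac{d}{d\lambda}\tr(J_xJ_y)&=\tr(X_x\epsilon\;J_y)+\tr(J_x\,X_y\epsilon)=i_x\alpha_y+i_y\alpha_x,\\
\tfrac{d}{d\lambda}\tr(dJ_x\,J_y)&=\tr\big(d(X_x\epsilon)\,J_y\big)+\tr(dJ_x\,X_y\epsilon)-\tr([J_x,J_y]\,d\epsilon).
\end{align*}
On the other hand,
\begin{align*}
\mathcal L_x\alpha_y&=\tr(X_xJ_y\,d\epsilon)+\tr\big(J_y\,d(X_x\epsilon)\big),\\
i_yd\alpha_x&=\tr(X_yJ_x\,d\epsilon)-\tr(dJ_x\,X_y\epsilon).
\end{align*}
With Eq.~\eqref{eq:cocycle}, these formulas give $\frac{d}{d\lambda}p_1(J)=D\alpha$. It remains to integrate over $\lambda$.
\end{proof}

We now build the space $Y$ to which this will be applied. Fix $a\in O$, with $O$ as in Corollary~\ref{cor:family}. Choose a complement $\mathfrak s$ to $B_a(\g,\cdot)$ in $\g^*$ and a complement $\mathfrak m$ to $\p_a$ in $\g$. Let $Y$ be the germ of $\mathfrak m\times\mathfrak s$ at the origin, with points $(\gamma,s)$ and linear coordinates $\gamma^i$ and $s^1,\dots,s^r$. A vector field is called vertical if it kills the $s^j$.

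Put $g=\exp\gamma$, an element of a Lie group with Lie algebra $\g$. For $x\in\g$, the equation
\begin{equation}\label{eq:theta}
\Ad_gx=\theta_x+(X_xg)g^{-1},\qquad\theta_x(\gamma,s)\in\p_{a+s},
\end{equation}
determines a vertical vector field $X_x$ and a map $\theta_x$, both holomorphic. For fixed $s$, the operators $X_x+\theta_x$ describe the action of left invariant vector fields on functions which are left equivariant under $\p_{a+s}$. Hence $x\mapsto X_x$ is a homomorphism, and $\theta$ satisfies Eq.~\eqref{eq:cocycle}. Define
$$c_x=(a+s)(\theta_x)+X_x\big((a+s)(\gamma)\big)-a(x)\in\cO .$$
Since $a+s$ vanishes on $[\p_{a+s},\p_{a+s}]$, we obtain
\begin{equation}\label{eq:c}
X_xc_y-X_yc_x=c_{[x,y]}+a([x,y]).
\end{equation}
At $\gamma=0$, Eq.~\eqref{eq:theta} reads $x=\theta_x+X_x$, so $c_x(0,s)=s(x)$.

Write $X_x=X_x^i\,\partial/\partial\gamma^i$ and introduce variables $\beta_i$ dual to the $\gamma^i$. Let $\ell_x$ be the linear part at the origin of the function $c_x+X^i_x\beta_i$ of $(\gamma,s,\beta)$.

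\begin{lem}\label{lem:etale}
The map $x\mapsto\ell_x$ is an isomorphism from $\g$ onto the span of the $\gamma^i$, $s^j$ and $\beta_i$.
\end{lem}

\begin{proof}
Consider the transposed map from $(\gamma,s,\beta)$-space to $\g^*$. It sends the $s$-directions onto $\mathfrak s$. It sends the $\beta$-directions onto the annihilator of $\p_a$, which is $B_a(\p_a,\cdot)$ because $\p_a$ is maximal isotropic. For $x\in\p_a$, Eq.~\eqref{eq:theta} gives $c_x(\gamma,0)=a([\gamma,x])+O(\gamma^2)$. So the image of $\gamma$ is $B_a(\gamma,\cdot)$ modulo that annihilator. The image of the transposed map therefore contains $B_a(\g,\cdot)+\mathfrak s=\g^*$. Finally, $2\dim\mathfrak m+r=\dim\g$.
\end{proof}

For a vertical vector field $X$, put $J_X=-(\partial X^i/\partial\gamma^j)$. The matrices $J_x=J_{X_x}$ describe the action of $\g$ on vertical vector fields in the coordinate frame.

\begin{prop}\label{prop:defect}
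For these matrices $J_x$, there is a linear map $\alpha:\g\to\Omega^1$ such that
$$D\alpha=p_1(J)+(\kappa,0).$$
\end{prop}

\begin{proof}
Let $x\in\g$ act on $\cO\otimes\g$ by $X_x+\ad x$. In a constant frame, this equivariant bundle has $p_1=(-2\kappa,0)$.

Now use the frame $\tilde e_i=\Ad_g^{-1}e_i(a+s)$. By Eq.~\eqref{eq:theta}, the matrix of $x$ in this frame is the matrix of $\ad\theta_x$ in the basis $e_i(a+s)$. It is upper triangular, with diagonal entries $\chi_i(\theta_x)$. So Lemma~\ref{lem:frame} and Corollary~\ref{cor:family} give
$$(-2\kappa,0)\equiv\sum_{i=1}^{l}p_1\big(\chi_i(\theta)\big)=2\sum_{i>b}p_1\big(\chi_i(\theta)\big).$$
Here we used that $p_1$ is unchanged when its argument changes sign.

The $\cO$-linear map $x\mapsto X_x$ from $\cO\otimes\g$ onto the vertical vector fields is equivariant. By Eq.~\eqref{eq:theta}, its kernel is spanned by $\tilde e_1,\dots,\tilde e_b$. The images of the other $\tilde e_i$ therefore form a frame of the vertical vector fields, and Lemma~\ref{lem:frame} gives
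$$p_1(J)\equiv\sum_{i>b}p_1\big(\chi_i(\theta)\big)\equiv(-\kappa,0).\qedhere$$
\end{proof}

\section{Free field modules}

We keep the notation of Section~\ref{sec:defect}. Let $W$ be the polynomial algebra in the variables $\gamma^i_k$, $s^j_k$ and $\beta_{i,k}$, $k\ge0$, each of degree $k+1$. Let $\hW$ be its completion by degree, filtered in the same way as $\hV$. Consider the series of operators
\begin{gather*}
\gamma^i(z)=\sum_{k\ge0}\Big(\gamma^i_kz^k-z^{-k-1}\frac{\partial}{\partial\beta_{i,k}}\Big),\qquad
\beta_i(z)=\sum_{k\ge0}\Big(\beta_{i,k}z^k+z^{-k-1}\frac{\partial}{\partial\gamma^i_k}\Big),\\
s^j(z)=\sum_{k\ge0}s^j_kz^k .
\end{gather*}
Multiplications are called creators and derivatives are called annihilators. Normal ordering puts the annihilators on the right.

Write $y=(\gamma,s)$. Let $e=(c,X,\alpha)$ be a triple consisting of a function, a vertical vector field and a $1$-form $\alpha=\alpha_\mu dy^\mu$ on $Y$. Expanding the coefficients in Taylor series, we put
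$$e(z)=\ :\!c(y(z))+X^i(y(z))\beta_i(z)+\alpha_\mu(y(z))\,\partial_zy^\mu(z)\!:\ =\sum_{m\in\mathbb Z}e[m]z^{-m-1}.$$

To see that this makes sense, give $z$ the degree $-1$. In the three basic series, each creator term then has total degree $1$ and each annihilator term has total degree $0$. A monomial of $e[m]$ with $p$ creators thus has degree
\begin{equation}\label{eq:degree}
p+\varepsilon-m-1,
\end{equation}
where $\varepsilon=1$ if it comes from $\alpha$ and $\varepsilon=0$ otherwise. Only finitely many normally ordered monomials contribute to the map between two given homogeneous components of $W$. Hence $e[m]$ is a continuous operator on $\hW$, with $e[m]F^n\subset F^{n-m-1}$.

The following formula is the usual one for chiral differential operators \cite{MSV,GMS}, with the $s^j$ as parameters. We identify a function $h$ with the triple $(h,0,0)$.

\begin{lem}\label{lem:wick}
For $e=(c,X,\alpha)$ and $e'=(c',X',\alpha')$, we have
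$$[e[m],e'[n]]=e''[m+n]+m\,h[m+n-1].$$
Here $h=\langle X+\alpha,X'+\alpha'\rangle-\tr(J_XJ_{X'})$. The function part of $e''$ is $Xc'-X'c$, and its remaining part is
$$\dorf{X+\alpha}{X'+\alpha'}-\tr(dJ_X\,J_{X'}).$$
\end{lem}

\begin{proof}
Each matrix entry of either side involves finitely many Taylor coefficients of $e$ and $e'$. We may thus assume that these are polynomial, and apply Wick's theorem \cite[Section 3.3]{Ka}. The nonzero contractions are
$$\beta_i(z)\gamma^j(z')\sim\frac{\delta_i^j}{z-z'},\qquad\gamma^j(z)\beta_i(z')\sim-\frac{\delta_i^j}{z-z'}.$$
Single contractions between functions and vector fields give a simple pole with residue $Xc'-X'c+[X,X']$. Those involving $1$-forms give
\begin{align*}
X(z)\alpha'(z')&\sim\frac{(i_X\alpha')(z')}{(z-z')^2}+\frac{(\mathcal L_X\alpha')(z')}{z-z'},\\
\alpha(z)X'(z')&\sim\frac{(i_{X'}\alpha)(z')}{(z-z')^2}-\frac{(i_{X'}d\alpha)(z')}{z-z'}.
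\end{align*}
The only double contraction is between $X$ and $X'$. It equals
$$-\frac{\tr\big(J_X(z)J_{X'}(z')\big)}{(z-z')^2}\sim-\frac{\tr(J_XJ_{X'})(z')}{(z-z')^2}-\frac{\tr(dJ_X\,J_{X'})(z')}{z-z'}.$$
Taking coefficients gives the formula.
\end{proof}

\begin{prop}\label{prop:free}
For $a\in O$, the Lie algebra $\widehat\g_a$ acts continuously on $\hW$, commuting with multiplication by power series in the $s^j_k$. There is an isomorphism of $\widehat\g_a$-modules $\iota:\hV\to\hW$ with $\iota(1)=1$ and $\iota(F^n)=F^n$ for all $n$.
\end{prop}

\begin{proof}
Take $\alpha$ as in Proposition~\ref{prop:defect} and put $e_x=(c_x,X_x,\alpha_x)$. Apply Lemma~\ref{lem:wick} to $e_x$ and $e_y$. By Proposition~\ref{prop:defect} and Eq.~\eqref{eq:c}, we find
$$h=\kappa(x,y),\qquad e''=e_{[x,y]}+a([x,y]).$$
Since the constant function $1$ has modes $1[m]=\delta_{m,-1}$, the operators $e_x[m]$ satisfy Eq.~\eqref{eq:affine} with $\mathbf 1=1$. They contain no derivative with respect to the $s^j_k$, so they commute with multiplication by these variables.

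The series $e_x(z)1$ has no negative powers of $z$. Hence $\g[t]$ kills $1\in\hW$, and we get a module map $\iota:V\to\hW$.

Let $k\ge1$. A monomial of $e_x(z)$ without creators has a negative power of $z$, since $c_x(0,0)=0$. So it does not occur in $e_x[-k]$. By Eq.~\eqref{eq:degree}, $e_x[-k]$ raises the degree by at least $k$, and its part of degree $k$ consists of monomials with exactly one creator and $\varepsilon=0$. Those without annihilators add up to multiplication by $\ell_x(\gamma_{k-1},s_{k-1},\beta_{k-1})$. The others do not increase length.

It follows that $\iota(V_n)\subset F^n$. The induced map $V_n\to W_n$ sends $x_1[-k_1]\cdots x_p[-k_p]$ to
$$\prod_{i=1}^p\ell_{x_i}(\gamma_{k_i-1},s_{k_i-1},\beta_{k_i-1})$$
plus terms of smaller length. It is bijective by Lemma~\ref{lem:etale} and the PBW theorem. So $\iota$ extends to a filtered isomorphism of the completions, which is equivariant by continuity.
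\end{proof}

\section{The lifting theorem}

We now allow $a$ to be any regular element. The following statement contains Theorem~C.

\begin{thm}\label{thm:lifting}
Let $a$ be regular, and let $y_1,\dots,y_r$ be a basis of $\g_a$.
\begin{enumerate}
\item The algebra $\z_a$ is commutative.
\item There are $S^1,\dots,S^r\in\z_a$ with $S^i-y_i[-1]\in F^2$.
\item Every formal Casimir at $a$ is a power series in the $\sigma(S^i)$. In particular, it lies in $\sigma(\z_a)$.
\end{enumerate}
\end{thm}

The proof compares the finite-dimensional spaces
$$K_n(a)=\{v\in\hV/F^{n+1}\mid x[m]v\in F^{n-m},\ \forall x\in\g,\ m\ge0\}.$$
They are well defined by Lemma~\ref{lem:split}, and $\z_a$ is their inverse limit. Let $\varrho_j$ be the dimension of the degree $j$ part of the polynomial algebra with $r$ generators in each positive degree. Put $R_n=\varrho_0+\dots+\varrho_n$.

\begin{lem}\label{lem:upper}
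If $a$ is regular, the kernel of $K_n(a)\to K_{n-1}(a)$ has dimension at most $\varrho_n$. Consequently, $\dim K_n(a)\le R_n$.
\end{lem}

\begin{proof}
The kernel consists of the $v\in V_n$ killed by all the operators $x[m]''$. By Lemma~\ref{lem:split}, the leading PBW term of such a $v$ is killed by all the derivations $y[-k]\mapsto\delta_{k,m+1}B_a(x,y)$. It therefore lies in the degree $n$ part of $S(t^{-1}\g_a[t^{-1}])$, which has dimension $\varrho_n$. The second assertion follows by induction from $K_0(a)=\C$.
\end{proof}

\begin{lem}\label{lem:generic}
If $a\in O$, then $\dim K_n(a)=R_n$, and the elements of $K_n(a)$ commute with each other in the algebra $\hV/F^{n+1}$.
\end{lem}

\begin{proof}
For a power series $P$ in the $s^j_k$, put $S_P=\iota^{-1}(P)$. Multiplication by $P$ is a continuous endomorphism of the $\widehat\g_a$-module $\hW$. Transported to $\hV$, it commutes with left multiplication by $\g_-$ and sends $1$ to $S_P$. So it is right multiplication by $S_P$, and $S_P\in\z_a$. Hence the $S_P$ commute with each other.

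Since $\iota(F^{n+1})=F^{n+1}$, the images of the $S_P$ form a subspace of $K_n(a)$ of dimension $R_n$. By Lemma~\ref{lem:upper}, this subspace is all of $K_n(a)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:lifting}]
The space $K_n(a)$ is the kernel of a linear map between fixed finite-dimensional spaces, and this map depends polynomially on $a$. Its kernel has dimension $R_n$ on the open set $O$, hence dimension at least $R_n$ everywhere. By Lemma~\ref{lem:upper}, the dimension is exactly $R_n$ at every regular point. So the spaces $K_n(a)$ form an algebraic vector bundle $K_n$ over the irreducible variety of regular elements.

The commutator in the fixed algebra $\hV/F^{n+1}$ defines an algebraic bundle map on $\wedge^2K_n$. It vanishes over $O$ by Lemma~\ref{lem:generic}, and hence everywhere. Passing to the limit in $n$ proves the first assertion.

Since $R_n-R_{n-1}=\varrho_n$, Lemma~\ref{lem:upper} shows that $K_n(a)\to K_{n-1}(a)$ is onto for every $n$. Thus $\z_a\to K_1(a)$ is onto. We have $x[0]\,y_i[-1]=[x,y_i][-1]\in F^1$, so $y_i[-1]\in K_1(a)$. This proves the second assertion.

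By Lemma~\ref{lem:basic}, $f^i=\sigma(S^i)$ is a formal Casimir at $a$, and its lowest term is $y_i$. Let $f$ be any nonzero formal Casimir at $a$, with lowest term $f_j$. Then $\{x,f_j\}_a=0$ for all $x$, so $f_j\in S^j(\g_a)$. Subtracting from $f$ a homogeneous polynomial of degree $j$ in the $f^i$ raises its order. Iterating, we write $f$ as a power series in the $f^i$. The same power series in the $S^i$ converges in $\z_a$ and has symbol $f$.
\end{proof}

\begin{rmk}
The spaces $K_n(a)$ are defined by linear equations over any field of definition of $\g$ and $a$. Theorem~\ref{thm:lifting}, and with it Theorems A, B and D, therefore hold over every field of characteristic zero, and in particular for real Lie algebras.
\end{rmk}

\section{Quantum shift algebras}

Let $U_\hbar$ be the $\C[\hbar]$-algebra generated by $\g[\tau]$, with relations $xy-yx=\hbar[x,y]$. It is free over $\C[\hbar]$, and $U_\hbar/\hbar U_\hbar=S(\g[\tau])$. The resolvent of the Nijenhuis operator of Example~\ref{ex:PN} gives the Lax operator
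$$L(u):x\mapsto(u-N)^{-1}x=\sum_{n\ge0}x\tau^n\,u^{-n-1},\qquad x\in\g .$$
For a formal function $f$ on $\g^*$, we write $f(L(u))\in S(\g[\tau])[[u^{-1}]]$ for the result of substituting these series into $f$.

Because $[N^ix,N^jy]=N^{i+j}[x,y]$, the formula
$$\Phi(x[-k])=\hbar^{k-1}(u-N)^{-k}x$$
defines a continuous algebra homomorphism $\Phi:\hV\to U_\hbar[[u^{-1}]]$. One checks on generators that
\begin{equation}\label{eq:Phi}
\Phi(Tv)=-\hbar\,\partial_u\Phi(v),\qquad\Phi(v)|_{\hbar=0}=\sigma(v)(L(u)).
\end{equation}
Write $\Phi(v)=\sum_n\Phi_n(v)u^{-n}$.

\begin{prop}\label{prop:commute}
If $a$ is regular, the elements $\Phi_n(S)$, for $S\in\z_a$ and $n\ge0$, commute with each other.
\end{prop}

\begin{proof}
Let $S,S'\in\z_a$. By Lemma~\ref{lem:basic} and Theorem~\ref{thm:lifting}, we have $[S,T^kS']=0$ for all $k\ge0$. Since $U_\hbar$ has no $\hbar$-torsion, Eq.~\eqref{eq:Phi} shows that $\Phi(S)$ commutes with all derivatives of $\Phi(S')$. In particular, it commutes with $(u\partial_u)^k\Phi(S')$. Taking the coefficient of $u^{-n}$, we get
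$$\sum_{j=0}^nj^k\,[\Phi_{n-j}(S),\Phi_j(S')]=0,\qquad k=0,\dots,n .$$
This Vandermonde system forces each commutator to vanish.
\end{proof}

\begin{proof}[Proof of Theorem A]
Setting $\tau=0$ and $\hbar=1$ gives a homomorphism $U_\hbar\to U(\g)$. Let $Q_n(S)$ be the image of $\Phi_n(S)$. The $Q_n(S)$, for $S\in\z_a$ and $n\ge0$, generate a subalgebra $\cA_a$. It is commutative by Proposition~\ref{prop:commute}, and its definition involves no choices.

Under this specialization, $\Phi(x[-k])$ becomes $xu^{-k}$. So $Q_n(S)$ is obtained from the degree $n$ component of $S$ by replacing each $x[-k]$ with $x$. A monomial of degree $n$ has length at most $n$, with equality only if all its factors are of the form $x[-1]$. Thus $Q_n(S)$ has PBW degree at most $n$, and its image in $S^n(\g)$ is the $n$-th component of $\sigma(S)$. By Theorem~\ref{thm:lifting}, $\gr\cA_a$ contains every component of every formal Casimir at $a$.
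\end{proof}

\begin{proof}[Proof of Theorem B]
The algebra $\gr\cA_a$ is Poisson commutative and contains $\mathcal B$. If $\mathcal B$ is maximal, the two coincide.

Suppose that $\mathcal B$ is freely generated by homogeneous elements $P_i$. Choose $\widehat P_i\in\cA_a$ with principal symbol $P_i$, and let $\cA$ be the algebra they generate. The monomials in the $\widehat P_i$ span $\cA$, because $\cA_a$ is commutative. Their principal symbols are the corresponding monomials in the $P_i$, which form a basis of $\mathcal B$. Hence $\gr\cA=\mathcal B$.
\end{proof}

Combining these theorems with Fact~\ref{fact}, we obtain

\begin{cor}\label{cor:complete}
Assume that the non-regular elements have codimension at least two, and let $a$ be regular. Then $\cA_a$ contains $b$ algebraically independent elements, so that the completely integrable system $\cF_a$ stays completely integrable after quantization. Under the hypotheses of the second part of Fact~\ref{fact}, the exact form of Vinberg's problem has a positive answer.
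\end{cor}

We turn to the Gaudin model. The universal inhomogeneous Gaudin algebra $\cG_a\subset S(\g[\tau])$ is generated by the coefficients of the series $f(L(u))$, where $f$ runs over the formal Casimirs at $a$. Evaluating $\tau$ at points $z_1,\dots,z_n$ turns $L(u)$ into $\sum_i\xi_i/(u-z_i)$. For a Casimir polynomial $F$ one then recovers the familiar generating function $F\big(a+\sum_i\xi_i/(u-z_i)\big)$. Theorem~D has the following precise meaning.

\begin{thm}
If $a$ is regular, there is a commutative $\C[\hbar]$-subalgebra $\cG_a^\hbar\subset U_\hbar$, free over $\C[\hbar]$, such that reduction modulo $\hbar$ induces an isomorphism $\cG_a^\hbar/\hbar\,\cG_a^\hbar\cong\cG_a$.
\end{thm}

\begin{proof}
Take $S^1,\dots,S^r$ as in Theorem~\ref{thm:lifting}. Let $\cG_a^\hbar$ be generated by the elements $\Phi_n(S^i)$, $n\ge1$, which commute by Proposition~\ref{prop:commute}. By Eq.~\eqref{eq:Phi} and the last part of Theorem~\ref{thm:lifting}, their reductions modulo $\hbar$ generate $\cG_a$. These reductions have no constant term, and their linear terms $y_i\tau^{n-1}$ are linearly independent. So they are algebraically independent. Since $U_\hbar$ has no $\hbar$-torsion, $\cG_a^\hbar$ is a polynomial algebra over $\C[\hbar]$ on the $\Phi_n(S^i)$, and the result follows.
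\end{proof}

\section{A Casimir polynomial without a global lift}

In this section $a=0$. The action of $\g[t]$ on $V$ is then homogeneous, and $\z_0\cap V$ is the center of the affine vertex algebra of critical level. For semisimple $\g$, the Feigin--Frenkel theorem implies that $\sigma$ maps this center onto $S(\g)^\g$.

Let $\g$ have the basis $h,e_+,e_-,p,q,c,w,d$. The elements $h,e_\pm$ form an $\mathfrak{sl}_2$-triple, and the other nonzero brackets are
\begin{gather*}
[h,p]=p,\quad[h,q]=-q,\quad[e_+,q]=p,\quad[e_-,p]=q,\quad[p,q]=c,\\
[d,p]=p,\quad[d,q]=q,\quad[d,c]=2c,\quad[d,w]=-2w .
\end{gather*}
A direct computation shows that
$$P=c\,(h^2+4e_+e_-)+2\,(hpq+e_+q^2-e_-p^2)$$
Poisson commutes with all basis vectors except $d$, and that $\{d,P\}=2P$. So $F=wP$ is a Casimir polynomial. Theorem~E is the following statement.

\begin{thm}
There is no $S\in\z_0$ with $\sigma(S)=F$.
\end{thm}

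\begin{proof}
We identify $V$ with $S(\g_-)$ by symmetrization, which is $\g$-equivariant. Lengths and coefficients of monomials refer to this identification.

Suppose that $S$ exists. Both the degree and the number of factors $w$ are gradings compatible with the action of $\g[t]$. So we may assume that $S\in V_4$ and that $S$ is linear in $w$. Write $S=S_4+S_3+S_2+S_1$, where $S_k$ has length $k$. Each $S_k$ is $\g$-invariant. Moreover $S_4=w[-1]\widehat P$, where $\widehat P$ is the symmetrization of $P$ in the variables $x[-1]$.

We first show that $S_3=0$. Invariance under $d$ and $\mathfrak{sl}_2$ gives
\begin{multline*}
S_3=\lambda_1\,c[-2]w[-1]d[-1]+\lambda_2\,c[-1]w[-2]d[-1]+\lambda_3\,c[-1]w[-1]d[-2]\\
+\lambda_4\,w[-1]\big(p[-2]q[-1]-q[-2]p[-1]\big).
\end{multline*}
Invariance under $w$ gives $\lambda_1=\lambda_2+\lambda_3=0$. Invariance under $c$ gives $\lambda_2=0$, and then invariance under $p$ gives $\lambda_4=0$.

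For $v\in V_4$, let $\varphi(v)$ be the coefficient of $c[-1]w[-1]$ in $d[2]v$, minus the sum of the coefficients of $c[-2]w[-1]$ and $c[-1]w[-2]$ in $d[1]v$. Since $S$ is invariant, $\varphi(S)=0$.

The form $\varphi$ vanishes on elements of length at most two. Indeed, for such $v$ the length two part of $d[m]v$ is computed by the derivation sending $y[-k]$ to $[d,y][m-k]$ if $k>m$, and to zero otherwise. As $\ad d$ is diagonal, only the monomials
$$c[-3]w[-1],\qquad c[-2]w[-2],\qquad c[-1]w[-3]$$
can contribute. On them $\varphi$ takes the values $2-2$, $\,2-2$ and $-2+2$. We conclude that $\varphi(S_4)=0$.

We now compute $\varphi(S_4)$ directly. For $x,y\in\g$, Eq.~\eqref{eq:affine} gives the following identities in $V=U(\g_-)$:
\begin{align*}
x[2]\,y[-1]^3&=-(\ad_y^3x)[-1],\\
x[1]\,y[-1]^3&=3\kappa(x,y)\,y[-1]^2+3\,y[-1]\,(\ad_y^2x)[-1]-(\ad_y^3x)[-2].
\end{align*}
The middle term on the last line is its own symmetrization plus $\frac32(\ad_y^3x)[-2]$. Let $R\in\g$ be the result of applying the symmetrization of $P$ to $d$ in the adjoint representation. By polarization, $d[2]\widehat P=-R[-1]$, and $d[1]\widehat P$ is $\frac12R[-2]$ plus terms of length two. These terms involve only the span of $h,e_\pm,p,q,c$, which commutes with $w$.

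The subalgebra $\mathfrak{sl}_2$ kills $d$ and $c$, so the first summand of $P$ contributes nothing to $R$. For $\eta\in\mathfrak{sl}_2$ and $v_1,v_2$ in the span of $p$ and $q$, the monomial $\eta v_1v_2$ contributes
$$-\tfrac16\big([v_1,[\eta,v_2]]+[v_2,[\eta,v_1]]\big).$$
Each of $hpq$, $e_+q^2$ and $-e_-p^2$ thus contributes $c/3$, and $R=2c$.

Finally, $\kappa(w,\cdot)=0$ and $w[m-1]\widehat P=0$ for $m\ge1$. Hence $d[m]S_4=w[-1]\,d[m]\widehat P$ for $m\ge1$. This gives $\varphi(S_4)=-2-1=-3$, a contradiction.
\end{proof}

\begin{rmk}
By Theorem~\ref{thm:lifting}, the polynomial $F$ does lift in the completion at every regular point. So the regularity hypothesis cannot be removed from Theorem~C. We do not know whether it can be removed from the inclusion $\gr\cA\supset\cM_a$ in Theorem~A; a proof would have to use a different construction.
\end{rmk}

\end{document}
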